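\documentclass[11pt]{amsart}
\usepackage{amsfonts, amssymb, amsthm}
\title{Homotopy types of homeomorphism groups of open 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{fact}{Fact}[section]

\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\T}{\mathbb T}
\newcommand{\RP}{\mathbb P}
\DeclareMathOperator{\Int}{Int}
\def\phi{\varphi}

\begin{document}

\begin{abstract}
Let $M$ be a connected orientable open 3-manifold, with no condition on its ends or its fundamental group. We determine exactly when the identity path-component $\HH(M)_1$ of its homeomorphism group has the weak homotopy type of a compact Lie group. This is so for every irreducible $M$. The Lie group is $SO(3)$ for $\R^3$, the torus for $\Sp^1\times\R^2$ and $\T^2\times\R$, the circle for the other irreducible manifolds with a fixed point free circle action, and trivial for all remaining irreducible manifolds. The reducible examples form a short list, outside which $\HH(M)_1$ has nonzero rational homology in every even degree.
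\end{abstract}

\maketitle

\section{Introduction}

Yagasaki \cite{Ya1}, building on Hamstrom's work on compact surfaces \cite{Ham}, showed that the identity component of the homeomorphism group of a noncompact connected surface is contractible or homotopy equivalent to a circle. In dimension three the counterpart of Hamstrom's theorem is the generalized Smale conjecture, which compares the diffeomorphism group of a closed manifold with a compact group acting on it. It is now a theorem (see Fact~\ref{closed} and the survey \cite{Sur}). Here we settle the corresponding problem for all orientable open 3-manifolds.

A manifold is \emph{open} if it is connected, noncompact and without boundary. Let $\HH(M)$ be the homeomorphism group of $M$ with the compact-open topology, and $\DD(M)$ the diffeomorphism group with the compact-open $C^\infty$-topology. For a topological group $\GG$, we write $\GG_0$ for the component and $\GG_1$ for the path-component of the identity. Let $\T^2$ be the torus, $\RP^3$ the real projective 3-space and $L(p,q)$ a lens space. We distinguish four types of orientable open 3-manifolds $M$:
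\begin{itemize}
\item[(A)] $M$ is irreducible.
\item[(B)] $M\cong N\setminus 1pt$, where $N$ is open and irreducible, or closed and aspherical, or $\Sp^3/\Gamma$ for a finite subgroup $\Gamma$ of $SU(2)$.
\item[(C)] $M\cong N\#\RP^3$, where $N$ is open and irreducible.
\item[(D)] $M\cong\Sp^3\setminus 3pts$, $\RP^3\setminus 2pts$ or $(\RP^3\#\RP^3)\setminus 1pt$.
\end{itemize}

\begin{theorem}\label{main}
Suppose $M$ is an orientable open $3$-manifold.

\noindent{\rm (I)} If $M$ is of one of the types {\rm (A)--(D)}, then there is a compact connected Lie group $G\subset\DD(M)$ such that $G\to\DD(M)_1$ and $G\to\HH(M)_1$ are weak homotopy equivalences. We have
\begin{itemize}
\item[(i)] $G=SO(3)$ if $M\cong\R^3$, $\Sp^2\times\R$ or $\RP^3\setminus 1pt$,
\item[(ii)] $G=\T^2$ if $M\cong\Sp^1\times\R^2$ or $\T^2\times\R$,
\item[(iii)] $G=\Sp^1$ if $M$ is any other irreducible manifold with a smooth fixed point free circle action, if $M$ is of type {\rm (D)}, or if $M\cong(\Sp^1\times\R^2)\setminus 1pt$, $(\Sp^1\times\R^2)\#\RP^3$ or $L(p,1)\setminus 1pt$ $(p\geq3)$,
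\item[(iv)] $G=1$ otherwise.
\end{itemize}
{\rm (II)} If $M$ is of none of these types, then $\pi_2(\HH(M))$ has an element of infinite order, and $H_{2j}(\HH(M)_1;\Q)\neq0$ for every $j\geq0$.
\end{theorem}

In particular, $\HH(M)_1$ is weakly contractible for every contractible open 3-manifold other than $\R^3$.

For a noncompact connected surface, $\HH(M)_0$ and $\DD(M)_0$ are $\ell_2$-manifolds \cite{Ya1,Ya2}. In dimension three this is replaced by an alternative, which explains the use of path-components in Theorem~\ref{main}.

\begin{corollary}\label{cor}
Suppose $M\not\cong\R^3$ is an orientable irreducible open $3$-manifold, and let $G$ be as above. Then either
\begin{itemize}
\item[(a)] $\DD(M)_0=\DD(M)_1$, and this group is homeomorphic to $G\times\ell_2$, or
\item[(b)] $\DD(M)_0$ has uncountably many path-components.
\end{itemize}
Case {\rm (a)} holds if $M$ is exhausted by compact connected submanifolds with incompressible boundary. Case {\rm (b)} holds if $M$ is exhausted by solid tori and $M\not\cong\Sp^1\times\R^2$. For the latter manifolds $\HH(M)_0$ also has uncountably many path-components, so it is not an ANR.
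\end{corollary}

The earlier work known to us on open 3-manifolds with wild ends concerns $\pi_0$. M.~S.~Brown \cite{Br} extended Waldhausen's isotopy theorem to eventually end-irreducible manifolds. Under the same hypothesis Myers \cite{My} studied mapping class groups of contractible manifolds, and he computed that of the Whitehead manifold. The hypothesis provides an exhaustion by surfaces which are incompressible outside a fixed compact set. A general irreducible open 3-manifold has no such exhaustion, and we do not assume one.

In Section 3 we use the theorems of Hatcher, Ivanov and Waldhausen to push spheres of diffeomorphisms to infinity. The infinite concatenation of deformations is the device of \cite{Ya1}. Only loops meet an obstruction, namely the tracks of points near infinity. In Section 4 we show that a nonzero obstruction forces a circle action. Gabai's theorem on the Thurston norm supplies the missing surfaces there. A nontrivial center of $\pi_1(M)$ would not suffice for this conclusion, as the exotic open solid tori of \cite{ST} show; Maillot \cite{Ma} obtains Seifert fibrations from the center under additional coarse geometric hypotheses. Section 5 treats reducible manifolds. The families of rotations along spheres used there are familiar from the compact case \cite{Ha2,HL}, for which see also \cite{BBS2}. Corollary~\ref{cor} is proved in Section 6.

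We do not treat nonorientable manifolds or manifolds with boundary, and in case (II) we do not compute the whole homotopy type. The $\ell_2$-manifold statement is proved only for diffeomorphisms.

\section{Preliminaries}

All 3-manifolds are smooth, orientable and separable, and submanifolds are smooth. A 3-manifold, connected or not, is \emph{irreducible} if every embedded 2-sphere bounds a ball. A connected irreducible 3-manifold which is not closed is aspherical, so its fundamental group is torsion free. We use freely Perelman's theorem that a closed 3-manifold with finite fundamental group is spherical \cite{MT}. In particular, aspherical 3-manifolds are irreducible. A subset is \emph{bounded} if its closure is compact. In an exhaustion $K_1\subset K_2\subset\cdots$ we require $K_i\subset\Int K_{i+1}$.

For compact 3-submanifolds $K\subset L$ of a manifold $M$ without boundary, let $\DD_K(M)=\{h\in\DD(M):h|_K=id\}$. Let $\EE_K(L,M)$ be the space of smooth embeddings $L\to M$ which are the identity on $K$. It is a separable Fr\'echet manifold, hence an ANR. For a compact 3-manifold $Q$, let $\DD_\partial(Q)$ be the group of diffeomorphisms which agree with the identity to infinite order along $\partial Q$. Fixing only the points of $\partial Q$ gives a homotopy equivalent group.

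\begin{fact}\label{basic}
Suppose $M$ is a 3-manifold without boundary.

(1) (\cite{Ce,Pa}) The restriction map $\DD_K(M)\to\EE_K(L,M)$ is a principal $\DD_L(M)$-bundle over a union of components. An isotopy of $L$ starting at the inclusion extends to a compactly supported isotopy of $M$.

(2) The inclusion $\DD(M)\to\HH(M)$ is a weak homotopy equivalence. This follows from the Smale conjecture \cite{Ha3} by smoothing theory \cite[Essay V]{KS}, which does not require $M$ to be compact.
\end{fact}

\begin{fact}\label{haken}
Suppose $Q$ is a compact connected irreducible 3-manifold with $\partial Q\neq\emptyset$. The boundary may be compressible.

(1) (\cite{Ha1,Iv,Ha3}, cf.\ \cite{HM}) $\pi_k(\DD_\partial(Q))=0$ for $k\geq1$.

(2) (\cite[Theorem 7.1]{Wa2}) An element of $\DD_\partial(Q)$ which is homotopic to $id_Q$ rel $\partial Q$ lies in $\DD_\partial(Q)_1$.

(3) (\cite{Wa1}) If $\pi_1(Q)$ has nontrivial center, then $Q$ has a Seifert fibration with orientable base.

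(4) (cf.\ \cite[Chapter VI]{Ja}) Suppose $Q$ has a Seifert fibration with orientable base. Then the regular fiber has infinite order in $\pi_1(Q)$, and it generates the center unless $Q$ is a solid torus or $\T^2\times[0,1]$. Every system of disjoint incompressible tori in $\Int Q$ is isotopic to a union of fibers. Some finite cover of $Q$ is $\Sigma\times\Sp^1$, where $\Sigma$ is a compact orientable surface with nonempty boundary.
\end{fact}

\begin{fact}\label{gabai}
(\cite[Corollary 6.18]{Ga1}) On $H_2$ of a compact oriented 3-manifold, the Thurston norm equals the norm defined by singular surfaces. In particular, if a positive multiple of an integral class is a sum of classes of singular tori, then the class is represented by a disjoint union of embedded spheres and tori.
\end{fact}

The next fact is needed only for reducible manifolds.

\begin{fact}\label{closed}
(1) (\cite{Ha1,Iv,Ha3,Ga2,HKMR,MS,BK1,BK2,BK3}) Let $N$ be a closed 3-manifold. If $N$ is aspherical, then $\pi_k(\DD(N))=0$ for $k\geq2$, and evaluation $\pi_1(\DD(N))\to\pi_1(N)$ is injective. If $N$ is spherical, then ${\rm Isom}(N)\to\DD(N)$ is a homotopy equivalence.

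(2) Let $Q_1$, $Q_2$ be compact connected irreducible 3-manifolds, neither of them a 3-sphere or a ball. Then the space of unparametrized 2-spheres in $\Int(Q_1\#Q_2)$ isotopic to the connecting sphere is weakly contractible. This goes back to Hatcher \cite{Ha2}. It is the case of two irreducible factors in the contractibility theorem for the space of separating systems \cite[\S3]{BBS1}.
\end{fact}

Finally, we record an immediate consequence of obstruction theory.

\begin{fact}\label{asph}
Suppose $X$ is a compact connected polyhedron and $Y$ is aspherical. A loop of maps $f_t:X\to Y$ is null-homotopic in the mapping space if the loop $f_t(x)$ is null-homotopic in $Y$ for some $x\in X$.
\end{fact}

\section{Relative isotopies on open 3-manifolds}

In this section $M$ is an open 3-manifold. A nonempty compact connected 3-submanifold $K$ of $M$ is \emph{admissible} if every component of $M\setminus K$ is unbounded and irreducible.

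Let $h_t$ $(0\leq t\leq1)$ be a loop in $\DD(M)$ based at $id_M$. The \emph{track} of $x\in M$ is the loop $t\mapsto h_t(x)$. We call $h_t$ \emph{trivial at infinity} if for every compact set $A$ there is a compact set $B$ such that the track of every $x\notin B$ lies in $M\setminus A$ and is null-homotopic there. For a compact family of homeomorphisms $f$, the union of the sets $f^{-1}(A)$ is compact. Hence tracks of distant points always avoid $A$, and triviality at infinity depends only on the homotopy class of the loop.

\begin{theorem}\label{push}
Suppose that $K$ is admissible, or that $K=\emptyset$, $M$ is irreducible and $M\not\cong\R^3$. Then

\noindent{\rm (1)} $\pi_k(\DD_K(M))=0$ for $k\geq2$,

\noindent{\rm (2)} every loop in $\DD_K(M)$ which is trivial at infinity is null-homotopic in $\DD_K(M)$.
\end{theorem}

The boundary of an admissible set may be compressible on both sides. This does no harm, because a homotopy in $M\setminus K$ takes place in a larger compact manifold, to which Fact~\ref{haken} applies. We begin with the elementary properties of admissible sets.

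\begin{lemma}\label{adm}
{\rm (1)} If $M$ is irreducible and $M\not\cong\R^3$, then $M$ has an admissible set.

\noindent{\rm (2)} If $K$ is admissible, then so is every compact connected $3$-submanifold $L\supset K$ whose complement has no bounded component. In particular $M$ is then exhausted by admissible sets.

\noindent{\rm (3)} If $K\subset\Int L$ are admissible, then $L\setminus\Int K$ is irreducible, and every torus component of $\partial L$ is incompressible in $M\setminus K$.

\noindent{\rm (4)} If $M$ is irreducible and $L$ is admissible, then $L$ is irreducible. If moreover a torus component of $\partial L$ is compressible in $M$, then $L$ is a solid torus.
\end{lemma}

\begin{proof}
(1) A manifold exhausted by balls is $\R^3$. So some compact connected 3-submanifold $K$ lies in no ball, and we may add to $K$ its bounded complementary components. A sphere in $M\setminus K$ bounds a ball in $M$. This ball does not contain $K$, so it misses $K$.

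(2) A sphere in $M\setminus L$ bounds a ball in $M\setminus K$. This ball does not contain $L$, so it misses $L$.

(3), (4) A ball whose boundary lies in $\Int L$ contains no component of $M\setminus L$, so it lies in $L$. This gives both irreducibility statements.

A compressible torus in an irreducible manifold bounds a compact submanifold $R$ which is a solid torus or lies in a ball. Suppose the torus is a component of $\partial L$. Each component of $M\setminus L$ is unbounded and misses $\partial R$, so it misses $R$. Hence $R=L$. This is impossible if $R\subset M\setminus K$, which proves (3). Also $L$ does not lie in the interior of a ball, since the boundary sphere would bound a second ball in $M\setminus L$ and $M$ would be closed. This proves (4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{push}]
Let $L$ be admissible with $K\subset\Int L$. It suffices to deform a based $k$-sphere $(k\geq2)$, or a based loop which is trivial at infinity, within $\DD_K(M)$ into $\DD_L(M)$. Indeed, we can then repeat the step along an exhaustion by admissible sets $K_i$ and concatenate the deformations. Every neighborhood of $id_M$ contains $\DD_{K_i}(M)$ for large $i$, so the concatenation extends continuously to a null-homotopy.

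(1) By Fact~\ref{basic}(1) we must show that $\pi_k(\EE_K(L,M))=0$ for $k\geq2$. A sphere in this space lies in $\EE_K(L,\Int P)$ for some admissible $P$. Consider the fibration
\[ \DD_\partial(P\setminus\Int L)\longrightarrow\DD_\partial(P\setminus\Int K)\longrightarrow\EE_K(L,\Int P). \]
By Lemma~\ref{adm} and Fact~\ref{haken}(1), the two groups have no homotopy in positive degrees. Hence $\pi_k(\EE_K(L,\Int P))=0$ for $k\geq2$.

(2) Let $h_t$ be a loop in $\DD_K(M)$ which is trivial at infinity. Take a compactly supported isotopy $\phi_t$ with $\phi_0=id_M$ and $\phi_t|_L=h_t|_L$. Then $g_t=h_t^{-1}\phi_t$ is a path in $\DD_L(M)$ from $id_M$ to $\phi_1$.

The loop $h_t^{-1}$ is homotopic to $h_{1-t}$, so it is trivial at infinity. Hence there is an admissible $P$, containing $L$ and the support of the isotopy $\phi_t$ in its interior, such that for $x\in\partial P$ the loop $g_t(x)=h_t^{-1}(x)$ is null-homotopic in $W=M\setminus\Int L$. Put $Q=P\setminus\Int L$. The homotopy $g_t|_Q:Q\to W$ is stationary on $\partial L$. The components of $W$ are aspherical, so by Fact~\ref{asph} and homotopy extension we can make it stationary on $\partial P$ as well, without changing its ends.

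The image of the new homotopy lies in $Q'=P'\setminus\Int L$ for some admissible $P'\supset P$. Extend the homotopy by the identity on $Q'\setminus Q$. This shows that $\phi_1|_{Q'}$ is homotopic to the identity rel $\partial Q'$. By Fact~\ref{haken}(2) there is a path $\psi_t$ from $id_M$ to $\phi_1$ supported in $Q'$.

The loop $\psi_t\phi_t^{-1}$ lies in $\DD_\partial(P'\setminus\Int K)$, where it is null-homotopic by Fact~\ref{haken}(1). Therefore $h_t$ is homotopic in $\DD_K(M)$ to the loop $\psi_t\phi_t^{-1}h_t$, which lies in $\DD_L(M)$.
\end{proof}

\section{Loops of diffeomorphisms and circle actions}

We now study loops which are not trivial at infinity. Taking the track of a base point defines a homomorphism $ev:\pi_1(\DD(M))\to\pi_1(M)$ whose image is central.

\begin{theorem}\label{loops}
Suppose $M$ is an irreducible open $3$-manifold other than $\R^3$ and $\Sp^1\times\R^2$. Then $ev$ is injective. If $\pi_1(\DD(M))\neq0$, then either $M\cong\T^2\times\R$, or $M$ has an effective fixed point free circle action whose principal orbit generates the center of $\pi_1(M)$.
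\end{theorem}

\begin{proposition}\label{rel}
If $K$ is an admissible set in an open $3$-manifold $M$, then $\DD_K(M)_1$ is weakly contractible.
\end{proposition}

A loop of diffeomorphisms sweeps a distant closed surface $F$ through a singular copy of $F\times\Sp^1$. The next lemma restricts the homology class of such a surface.

\begin{lemma}\label{tori}
Suppose $W$ is an irreducible open $3$-manifold, $F$ is a closed connected oriented surface, and $f:F\times\Sp^1\to W$ sends the circle factor to an element $z\neq1$ of $\pi_1(W)$. Then

\noindent{\rm (1)} $f_*[F]\in H_2(W;\Q)$ is a linear combination of classes of singular tori,

\noindent{\rm (2)} if $X\supset W$ is an aspherical manifold in which $z$ is null-homotopic, then $f_*[F]=0$ in $H_2(X;\Q)$.
\end{lemma}

\begin{proof}
The group $\Gamma=f_*\pi_1(F\times\Sp^1)$ is finitely generated, and $z$ is a central element of infinite order. Let $W_\Gamma$ be the corresponding cover of $W$. By \cite{Sc} there is a compact connected 3-submanifold $C\subset W_\Gamma$ whose inclusion is an isomorphism on $\pi_1$. Since $W_\Gamma$ is irreducible, we may fill in the boundary spheres of $C$. A group with nontrivial center is not a proper free product, so $C$ is irreducible. Thus $C\subset W_\Gamma$ is a homotopy equivalence.

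By Fact~\ref{haken}(3),(4), $C$ has a finite cover $C'=\Sigma\times\Sp^1$. Some power $z^m$ $(m>0)$ is central in $\pi_1(C')$, so it is a nonzero power $c^l$ of the circle factor $c$. (When $\Sigma$ is an annulus, we choose the product structure so that this holds.) The map $H_2(C';\Q)\to H_2(W_\Gamma;\Q)$ is onto, and $H_2(C')$ is generated by the tori $\gamma\times\Sp^1$, where $\gamma$ is a loop in $\Sigma$. Since $f$ lifts to $W_\Gamma$, we obtain (1).

In case (2), $c^l$ is null-homotopic in $X$. So the $|l|$-fold cover of each torus $\gamma\times\Sp^1$ in the circle direction extends to a map of a solid torus into $X$.
\end{proof}

We apply this lemma in the following setting. Given a loop $h_t$ and an admissible set $A$, call an admissible set $B$ \emph{large for $A$} if $\bigcup_th_t^{-1}(A)\subset\Int B$. For a component $E$ of $M\setminus\Int B$, the tracks define a map $E\times\Sp^1\to M\setminus A$. So the tracks of the points of $E$ are all essential or all null-homotopic in $M\setminus A$. In the first case Lemma~\ref{tori} applies to each component of $\partial E$.

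\begin{proof}[Proof of Proposition~\ref{rel}]
By Theorem~\ref{push} it suffices to show that every loop in $\DD_K(M)$ is trivial at infinity. Let $A\supset K$ be admissible, let $B$ be large for $A$, and let $E$ be a component of $M\setminus\Int B$. Every point of $M\setminus\Int K$ can be joined within this set to a point of $\partial K$, whose track is constant. So the tracks of the points of $E$ are null-homotopic in $M\setminus K$. If they were essential in $M\setminus A$, Lemma~\ref{tori}(2) would give $[\partial E]=0$ in $H_2(M\setminus K;\Q)$. This is false, since a proper ray from $K$ to an end of $E$ has intersection number $\pm1$ with $\partial E$.
\end{proof}

\begin{lemma}\label{exh}
Suppose $M\not\cong\R^3$ is irreducible and open, and $h_t$ is a loop which is not trivial at infinity. Then there is an admissible set $A_0$ such that the tracks of all points outside some compact set are essential in $M\setminus A_0$. Moreover, $M$ is exhausted by admissible sets bounded by tori.
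\end{lemma}

\begin{proof}
By assumption there is an admissible set $A_0$ such that an unbounded set of points have tracks which are essential in $M\setminus A_0$. Let $B$ be large for $A_0$. Some component $E$ of $M\setminus\Int B$ has essential tracks in $M\setminus A_0$. If the tracks are essential in $M$, the first assertion is clear. Otherwise $[\partial E]=0$ in $H_2(M;\Q)$ by Lemma~\ref{tori}(2). A proper line from an end of $E$ to an end of another component would have intersection number $\pm1$ with $\partial E$. Hence $E=M\setminus\Int B$, and the first assertion follows again.

Now let $A\supset A_0$ be any admissible set. Choose $B$ large for $A$, and so large that all points of $M\setminus\Int B$ have essential tracks in $M\setminus A_0$, hence also in $M\setminus A$. By Lemma~\ref{tori}(1), a positive multiple of $[\partial B]$ is a sum of classes of singular tori in some compact submanifold of $M\setminus A$. By Fact~\ref{gabai}, $\partial B$ is homologous in $M\setminus A$ to an embedded union $T$ of spheres and tori. The spheres bound balls in $M\setminus A$, so we discard them.

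Every proper ray starting in $A$ has intersection number $1$ with $\partial B$, and therefore meets $T$. So the component of $M\setminus T$ containing $A$ is bounded. Remove from it a thin open neighborhood of $T$, and add the bounded complementary components. By Lemma~\ref{adm}(2) the result is an admissible set which contains $A$ and is bounded by tori.
\end{proof}

The next two lemmas deal with compressible and incompressible tori respectively.

\begin{lemma}\label{solid}
Suppose $M$ is exhausted by admissible solid tori $L_1\subset L_2\subset\cdots$, and $j\geq2$. If $\pi_1(L_l\setminus\Int L_j)$ has nontrivial center for infinitely many $l$, then $M\cong\Sp^1\times\R^2$.
\end{lemma}

\begin{proof}
For such an $l$, the manifold $Q=L_l\setminus\Int L_j$ has a Seifert fibration with orientable base. A solid torus contains no nonseparating torus, so the base is an annulus. Let $\alpha_1,\dots,\alpha_r\geq2$ be the orders of its cone points.

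If the fiber is a meridian of $L_j$, then $\Z\cong\pi_1(L_l)\cong\Z*\Z/\alpha_1*\cdots*\Z/\alpha_r$, so $r=0$. Otherwise the fibration extends over $L_j$, and $\pi_1(L_l)$ maps onto $\Z/\alpha_1*\cdots*\Z/\alpha_r$, so $r\leq1$. In both cases Fact~\ref{haken}(4) shows that every incompressible torus in $Q$ is boundary parallel.

This applies to the tori $\partial L_i$ $(j<i<l)$ by Lemma~\ref{adm}(3). Hence at most one of the regions $L_{i+1}\setminus\Int L_i$ $(j\leq i<l)$ is not $\T^2\times[0,1]$. Since $l$ is arbitrarily large, all these regions are products from some index on.
\end{proof}

\begin{lemma}\label{seif}
Suppose $M$ is irreducible and is exhausted by admissible sets $L_i$ with $\partial L_i$ incompressible in $M$. Suppose each $\pi_1(L_i)$ has nontrivial center. Then either $M\cong\T^2\times\R$, or $M$ has an effective fixed point free circle action whose principal orbit generates the center of $\pi_1(L_i)$ for all large $i$, and hence the center of $\pi_1(M)$.
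\end{lemma}

\begin{proof}
Each $L_i$ has a Seifert fibration with orientable base and is not a solid torus. If infinitely many $L_i$ are $\T^2\times[0,1]$, then the regions between them are products and $M\cong\T^2\times\R$. So assume that no $L_i$ is $\T^2\times[0,1]$. Then the regular fiber of any Seifert fibration of $L_i$ with orientable base generates the center of $\pi_1(L_i)$.

Suppose such a fibration of $L_i$ is given. Choose one of $L_{i+1}$, and isotope it so that $\partial L_i$ is a union of fibers. We then have two fibrations of $L_i$. Both regular fibers generate the center of $\pi_1(L_i)$, so we can orient them to represent the same element. Since $\partial L_i$ is incompressible, the oriented fibers are isotopic on each component of $\partial L_i$. After an adjustment in a collar, the given fibration of $L_i$ and the new fibration of $L_{i+1}\setminus\Int L_i$ fit together.

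By induction we obtain a Seifert fibration of $M$ with coherently oriented fibers, in which every $L_i$ is a union of fibers. Its fibers are the orbits of the required action.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{loops}]
Let $h_t$ be an essential loop in $\DD(M)$. By Theorem~\ref{push}(2) it is not trivial at infinity. Take $A_0$ and an exhaustion $L_i\supset A_0$ as in Lemma~\ref{exh}. The tracks of all distant points are essential in $M\setminus L_1$. By Lemma~\ref{adm}(4) we may pass to a subsequence so that either every $L_i$ is a solid torus, or every $\partial L_i$ is incompressible in $M$.

In the first case choose $j\geq2$ so that the tracks of all points of $M\setminus\Int L_j$ lie in $M\setminus L_1$ and are essential there. Choose a point $x$ whose track $z$ avoids $L_j$. For all large $l$, this track lies in $Q=L_l\setminus\Int L_j$. The map $Q\times\Sp^1\to M\setminus L_1$ given by the tracks shows that $z$ commutes with the image of $\pi_1(Q,x)$ in $\pi_1(M\setminus L_1,x)$. By Lemma~\ref{adm}(3), $\pi_1(Q,x)$ injects into this group. So $z$ is a nontrivial central element of $\pi_1(Q,x)$. Lemma~\ref{solid} now gives $M\cong\Sp^1\times\R^2$, which was excluded.

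Thus the second case holds. The components of $M\setminus L_1$ are then $\pi_1$-injective in $M$, so $z=ev[h_t]\neq1$. This proves that $ev$ is injective. For large $i$ the element $z$ lies in the subgroup $\pi_1(L_i)$ of $\pi_1(M)$ and is central there. Lemma~\ref{seif} completes the proof.
\end{proof}

\section{The homotopy types of the identity path-components}

In this section we prove Theorem~\ref{main}. By Fact~\ref{basic}(2) we may pass freely between diffeomorphisms and homeomorphisms. Note that $N\#\R^3\cong N\setminus 1pt$.

\medskip
\noindent{\bf Case (I).} We need two lemmas which pass from $N$ to $N\#\R^3$ and $N\#\RP^3$. Let $N$ be a connected 3-manifold without boundary. We write $\HH(N,p)$ and $\DD(N,p)$ for the stabilizers of a point $p$. An isotopy of $N\setminus p$ starting at the identity fixes the end $p$. Extension over $p$ therefore identifies the singular complexes of $\HH(N\setminus p)_1$ and $\HH(N,p)_1$.

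\begin{lemma}\label{punct}
Suppose a compact connected Lie group $G$ acts smoothly on $N$, and $G\to\HH(N)_1$ is a weak homotopy equivalence. Suppose the inclusion of the orbit $Gp\subset N$ is injective on $\pi_1$ and bijective on $\pi_k$ for $k\geq2$. Then the identity component $(G_p)_0$ of the stabilizer maps to $\HH(N\setminus p)_1$ by a weak homotopy equivalence.
\end{lemma}

\begin{proof}
Apply the five lemma to the homotopy sequences of the bundles $G_p\to G\to Gp$ and $\HH(N,p)\to\HH(N)\to N$.
\end{proof}

\begin{lemma}\label{blow}
Suppose $N$ is irreducible and $N\not\cong\Sp^3$, $\R^3$. Suppose $G\subset\DD(N,p)$ is a compact connected Lie group such that $G\to\DD(N,p)_1$ is a weak homotopy equivalence. Then $G$ acts effectively on $M=N\#\RP^3$, and $G\to\DD(M)_1$ is a weak homotopy equivalence.
\end{lemma}

\begin{proof}
Write $M=N^\circ\cup_SR$, where $N^\circ$ is the complement of an open ball about $p$ on which $G$ acts linearly, and $R$ is the complement of a round open ball in $\RP^3$. The standard action of $SO(3)$ on the sphere $S$ extends over $R$, so $G$ acts on $M$.

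The space of spheres in $M$ isotopic to $S$ is weakly contractible by Fact~\ref{closed}(2). When $N$ is open, we apply that fact to $L\#\RP^3$ for an exhaustion of $N$ by admissible sets $L$. Hence $\DD(M)$ has the same homotopy groups in positive degrees as the subgroup preserving $N^\circ$ and $R$. By uniqueness of collars, this subgroup is weakly equivalent to the fiber product $\DD(N^\circ)\times_{\DD(S)}\DD(R)$.

By uniqueness of tubular neighborhoods and Smale's theorem $\DD(\Sp^2)\simeq O(3)$, we have weak equivalences $\DD(N^\circ)\simeq\DD(N,p)$ and $\DD(R)\simeq\DD(\RP^3,pt)$. By Fact~\ref{closed}(1) it follows that $SO(3)\to\DD(R)_1$ is a weak equivalence. So the fibration $\DD(R)\to\DD(S)$ is bijective on $\pi_k$ for $k\geq1$. The same then holds for the projection of the fiber product to $\DD(N^\circ)$. All these identifications are compatible with the inclusions of $G$.
\end{proof}

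\begin{proof}[Proof of Theorem~\ref{main}\,{\rm (I)}]
\emph{Type} (A). For $\R^3$ we have the elementary equivalence $\DD(\R^3)_1\simeq SO(3)$. Let $M\not\cong\R^3$. By Theorem~\ref{push}(1) it remains to find a torus $G$ for which $\pi_1(G)\to\pi_1(\DD(M))$ is bijective.

For $\Sp^1\times\R^2$, the tracks of distant points define a homomorphism from $\pi_1(\DD(M))$ to the fundamental group $\Z^2$ of the end. It is injective by Theorem~\ref{push}(2), and it is bijective on $\pi_1$ of the standard $\T^2$.

For the other manifolds we use Theorem~\ref{loops}. If $M\cong\T^2\times\R$, then $ev$ is bijective on $\pi_1(\T^2)$. If $M\not\cong\T^2\times\R$ and $\pi_1(\DD(M))\neq0$, then the circle action of that theorem generates the center of $\pi_1(M)$, so it generates $\pi_1(\DD(M))\cong\Z$. Conversely, if $M$ has a fixed point free circle action, then its orbits are essential by Fact~\ref{haken}(4), applied to compact invariant submanifolds. So $\pi_1(\DD(M))\neq0$ in that case.

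\emph{Type} (B). If $N$ is closed and aspherical, then $\HH(N,p)_1$ is weakly contractible by Fact~\ref{closed}(1) and the homotopy sequence of $\HH(N)\to N$. In the other cases we use Lemma~\ref{punct}.

For $N=\R^3$ take $p=0$; the stabilizer is $SO(3)$. For $N=\Sp^1\times\R^2$ take $p$ on the core circle; the stabilizer is $\Sp^1$. For any other irreducible open $N$, the orbits are points or $\pi_1$-injective circles or tori, and the stabilizers are finite.

For $N=\Sp^3/\Gamma$ with $\Gamma\subset SU(2)$, the group ${\rm Isom}(N)_0$ is transitive. The stabilizer is a subgroup of $SO(3)$ of the same dimension as the centralizer of $\Gamma$ in $SU(2)$. Its identity component is $SO(3)$ if $|\Gamma|\leq2$, is $\Sp^1$ if $\Gamma$ is cyclic of order at least $3$, and is trivial otherwise.

\emph{Type} (C). The manifold $\R^3\#\RP^3$ is of type (B). For $N\not\cong\R^3$, apply Lemma~\ref{blow} to the identity components of the stabilizers just found.

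\emph{Type} (D). Here $M=N\setminus p$ with $N=\Sp^2\times\R$, $\RP^3\setminus 1pt$ or $\RP^3\#\RP^3$. In each case $SO(3)\to\HH(N)_1$ is a weak equivalence, by type (B) and Lemma~\ref{blow}. A principal orbit is a 2-sphere, which lifts to a deformation retract of the universal cover $\Sp^2\times\R$. Lemma~\ref{punct} gives $G=\Sp^1$.
\end{proof}

\noindent{\bf Case (II).} The essential 2-spheres of homeomorphisms come from rotations along an embedded sphere.

\begin{proposition}\label{twist}
Suppose an open $3$-manifold $M$ contains a sphere $S$ which is nonseparating, or which splits $M$ as $N_1\#N_2$ with neither $N_i$ homeomorphic to $\Sp^3$, $\R^3$ or $\RP^3$. Then $\pi_2(\HH(M))$ has an element of infinite order.
\end{proposition}

\begin{proof}
Identify a neighborhood of $S$ with $\Sp^2\times[0,1]$, and let $M'=M\setminus(\Sp^2\times(0,1))$. Let $D$ be a 2-disk. A map $\rho:D\times[0,1]\to SO(3)$ which sends the boundary to $1$ defines homeomorphisms $\tau_u$ $(u\in D)$ by
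\[ \tau_u(y,s)=(\rho(u,s)y,s)\ \text{ on }\Sp^2\times[0,1],\qquad\tau_u=id\ \text{ on }M'. \]
This gives a homomorphism $\Z\cong\pi_3(SO(3))\to\pi_2(\HH(M))$. We show that it is injective.

Suppose $\rho$ represents $m\in\Z$, and $\tau$ has a null-homotopy $F:D\times[0,1]\to\HH(M)$ rel $\partial D$. On the boundary of $D\times[0,1]$, the values of $F$ fix $M'$ pointwise. So evaluation gives a map
\[ \Phi:\Sp^3\times M'\longrightarrow M \]
which is the inclusion on $*\times M'$. Let $w(x)\in\pi_3(M,x)$ be the class of $\Phi|_{\Sp^3\times x}$. Take an arc $\alpha=y\times[0,1]$ with end points $x_1$, $x_2$, and use it to identify these base points. Consider the map $(u,t,s)\mapsto F(u,t)(y,s)$ on the boundary of $D\times[0,1]\times[0,1]$. Two faces give $w(x_1)$ and $w(x_2)$, one face is $(u,s)\mapsto(\rho(u,s)y,s)$, and the rest maps into $\alpha$. Evaluation $SO(3)\to\Sp^2$ is bijective on $\pi_3$, so
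\begin{equation}\label{eq}
w(x_1)-w(x_2)=\pm m\,(\iota\circ\eta),
\end{equation}
where $\iota$ is the inclusion of $S$ and $\eta$ is the Hopf map.

The universal cover $\tilde M$ is a simply connected open 3-manifold, so it is homotopy equivalent to a wedge of 2-spheres. Put $V=H_2(\tilde M;\Q)$. By the Bott--Samelson theorem, $H_*(\Omega\tilde M;\Q)$ is the tensor algebra on $V$. The Hurewicz map of the loop space gives natural homomorphisms $\lambda:\pi_{k+1}(\tilde M)\to V^{\otimes k}$. For $w\in\pi_3(\tilde M)$ and $\xi\in\pi_2(\tilde M)$ they satisfy (cf.\ \cite{Wh})
\[ \lambda(\xi\circ\eta)=\pm\,\xi\otimes\xi,\qquad\lambda[w,\xi]=\pm(\lambda w\otimes\xi-\xi\otimes\lambda w), \]
where $[w,\xi]$ is the Whitehead product. Fix a lift of $\Sp^2\times[0,1]$ to $\tilde M$, and let $\sigma\in V$ be its class.

(a) Suppose $S$ is nonseparating. Take $a\in H^2(M;\Q)$ with $\langle a,[S]\rangle=1$, and regard it as a linear form on $V$. Then $(a\otimes a)\lambda:\pi_3(M)\to\Q$ is invariant under $\pi_1(M)$. Since $M'$ is connected, this homomorphism takes the same value on $w(x_1)$ and $w(x_2)$. By (\ref{eq}), $m=0$.

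(b) Suppose $S$ separates. Let $M_i\subset N_i$ be the component of $M'$ containing $x_i$. Let $U_i$ be the component of its preimage in $\tilde M$ adjacent to the chosen lift; it is the universal cover of $M_i$.

Both sides of a lift of $S$ in $\tilde M$ are unbounded. This is clear for the side of $U_i$ if $M_i$ is noncompact. If $M_i$ is compact, then $\pi_1(M_i)\neq1$, so that side contains a cover of the other component of $M'$, which is noncompact. It follows that $\sigma\neq0$ and $H_3(\tilde M,U_i)=0$. Hence $H_2(U_i;\Q)$ injects into $V$.

We claim that $\lambda w(x_i)=0$ for $i=1,2$. Suppose first that $\dim H_2(U_i;\Q)\geq2$. The map $\Phi$ lifts to $\Sp^3\times U_i\to\tilde M$, so $[w(x_i),\xi]=0$ for all $\xi\in\pi_2(U_i)$. If $\omega\in V\otimes V$ and $0\neq\xi\in V$ satisfy $\omega\otimes\xi=\xi\otimes\omega$, then $\omega$ is a multiple of $\xi\otimes\xi$. Applying this to two independent classes $\xi$ gives the claim.

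Suppose next that $\dim H_2(U_i;\Q)\leq1$. By Poincar\'e duality, the simply connected manifold $\Int U_i$ then has at most two ends. Each of the $|\pi_1(N_i)|$ boundary spheres of $U_i$ contributes an end. If $N_i$ were closed, it would be $\Sp^3$ or $\RP^3$. So $N_i$ is open, simply connected and one-ended. Thus it is contractible, and therefore irreducible. Since $N_i\not\cong\R^3$, it has an admissible set $K$ whose interior contains the closed ball $cl(N_i\setminus M_i)$. For a sufficiently distant point $x\in M_i$, the sphere $\Phi(\Sp^3\times x)$ avoids the compact set $K\cap M_i$. It then lies in a component of $N_i\setminus K$, which is aspherical. So $w(x)=0$, and $w(x_i)=0$ because $M_i$ is connected. This proves the claim.

Now (\ref{eq}) gives $m\,\sigma\otimes\sigma=0$, so $m=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\,{\rm (II)}]
By the Milnor--Moore theorem \cite{MM}, $H_*(\HH(M)_1;\Q)$ is the enveloping algebra of $\pi_*(\HH(M)_1)\otimes\Q$. A nonzero element of degree 2 in this Lie algebra has nonzero powers. So it suffices to show that $M$ is of one of the types (A)--(D) whenever $\pi_2(\HH(M))$ is a torsion group.

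Assume this, and let $M$ be reducible. By Proposition~\ref{twist}, every sphere in $M$ separates and splits off $\Sp^3$, $\R^3$ or $\RP^3$. Hence $M\cong N\#R$ with $R\in\{\R^3,\RP^3\}$, and every sphere in $N$ separates.

Suppose $N$ is reducible, say $N\cong N_1\#N_2$ with $N_1,N_2\not\cong\Sp^3$. Then $M\cong N_1\#(N_2\#R)$. The manifold $N_2\#R$ is reducible, so it is none of $\Sp^3$, $\R^3$, $\RP^3$. Hence $N_1\in\{\R^3,\RP^3\}$, and by symmetry the same holds for $N_2$. Since $M$ is noncompact, it is of type (D).

Suppose $N$ is irreducible. If $N$ is open, then $M$ is of type (B) or (C). If $N$ is closed, then $M\cong N\setminus p$, and it remains to consider a spherical $N=\Sp^3/\Gamma$ with $\Gamma\subset SO(4)=(SU(2)\times SU(2))/\pm1$. The group ${\rm Isom}(N)_0$ is a quotient of the identity component of the centralizer of $\Gamma$. If $\Gamma$ lies in neither factor $SU(2)$, this group is a torus. Then $\pi_3(\HH(N))=0$ by Fact~\ref{closed}(1), so $\pi_3(N)\cong\Z$ injects into $\pi_2(\HH(N,p))\cong\pi_2(\HH(M))$. This contradicts the assumption, so $M$ is of type (B).
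\end{proof}

\section{The topological types of the identity components}

It remains to prove Corollary~\ref{cor}. Step (2) below follows the argument for surfaces in \cite[\S4]{Ya1}, with covering spaces of the embedding spaces in place of the embedding spaces themselves.

\begin{fact}\label{inf}
(1) (\cite{Han}) A metric space $X$ is an ANR if, for every $\varepsilon>0$, $id_X$ is $\varepsilon$-homotopic to a map which factors through an ANR.

(2) (\cite{DT,Hen}) A Polish group which is an ANR and is not locally compact is an $\ell_2$-manifold. Homotopy equivalent $\ell_2$-manifolds are homeomorphic.

(3) If a Polish group $\GG$ has countably many path-components, then $\GG_1$ is open. Indeed, $\GG_1$ is analytic and nonmeager, so Pettis' theorem \cite[9.9]{Ke} applies.
\end{fact}

We also use the following remark. Suppose a closed incompressible surface splits a 3-manifold into pieces, and $Q$ is a piece whose fundamental group is not carried by a single boundary component. Then $\pi_1(Q)$ fixes exactly one vertex of the dual tree. So its centralizer in the whole fundamental group is its own center.

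\begin{proof}[Proof of Corollary~\ref{cor}]
Write $\DD=\DD(M)$. Take an exhaustion by admissible sets $K_i$, and put $\GG^i=\DD_{K_i}(M)_1$.

(1) \emph{The alternative.} By Fact~\ref{basic}(1), the subgroup $\DD_1\cdot\DD_{K_i}(M)$ is the preimage of a component of $\EE_\emptyset(K_i,M)$. So it is open, and it contains $\DD_0$. As this holds for all $i$, the group $\DD_0$ is the closure of $\DD_1$. By Fact~\ref{inf}(3), either $\DD_0=\DD_1$ or (b) holds.

(2) \emph{The topological type.} Suppose $\DD_0=\DD_1$. Then $\DD_1\cap\DD_{K_i}(M)$ is a Polish group. It has countably many path-components, since $\pi_1(\EE_\emptyset(K_i,M))$ is countable. So $\GG^i$ is open and closed in it. By Fact~\ref{basic}(1), the coset spaces $\DD_1/\GG^i$ and $\GG^i/\GG^{i+1}$ are therefore covering spaces of components of embedding spaces. In particular they are ANRs, and the quotient maps onto them are principal bundles.

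By Proposition~\ref{rel}, the ANR $\GG^i/\GG^{i+1}$ is weakly contractible, so it is an AR. Thus the bundle $\GG^i\to\GG^i/\GG^{i+1}$ is trivial, and $\GG^i$ strongly deformation retracts onto $\GG^{i+1}$. Concatenating these deformations shows that each $\GG^i$ is contractible.

Consequently the bundle $\DD_1\to\DD_1/\GG^i$ is trivial, and the identity of $\DD_1$ is homotopic along the fibers to a map which factors through the base. Elements of one fiber agree on $K_i$. Choose a compatible metric $\sum_j2^{-j}d_j$ on $\DD$, where $d_j\leq1$ depends only on restrictions to $K_j$. Then the fibers have diameter at most $2^{-i}$. By Fact~\ref{inf}(1), $\DD_1$ is an ANR. The weak equivalence $G\to\DD_1$ is thus a homotopy equivalence, and Fact~\ref{inf}(2) gives $\DD_1\cong G\times\ell_2$.

(3) \emph{Incompressible exhaustions.} Suppose $M$ has such an exhaustion. After adding bounded complementary components, we may assume that every $\partial K_i$ is incompressible. Let $Z_i$ be the centralizer of $\pi_1(K_i)$ in $\pi_1(M)$; these groups decrease. If infinitely many $K_i$ are products $F\times[0,1]$, then $M\cong F\times\R$ and $\pi_1(K_i)=\pi_1(M)$ for large $i$. Otherwise the remark above applies for large $i$, by \cite[Theorem 10.2]{Hem}. In both cases $Z_i$ is eventually the center of $\pi_1(K_i)$. Either it is eventually trivial or Lemma~\ref{seif} applies. So for large $i$, $Z_i$ lies in the image of $ev$.

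We claim that $\DD_1\cap\DD_{K_i}(M)=\GG^i$ for these $i$. Let $g_t$ be a path from $id_M$ to $g\in\DD_{K_i}(M)$. The track of a point of $K_i$ lies in $Z_i$. After multiplying $g_t$ by a loop, we may assume that this track is null-homotopic. Extend $g_t|_{K_i}$ to an isotopy $\phi_t$ supported in the interior of an admissible set $P$ in which the track is null-homotopic. By Fact~\ref{asph}, $\phi_1|_P$ is homotopic to the identity rel $K_i\cup\partial P$.

Each component $Q$ of $P\setminus\Int K_i$ is aspherical and $\pi_1$-injective in $P$, so it is a retract of the corresponding cover of $P$. Hence $\phi_1|_Q$ is homotopic to the identity in $Q$ rel $\partial Q$. Fact~\ref{haken}(2) gives $\phi_1\in\GG^i$. Since $\phi_t^{-1}g_t$ is a path in $\DD_{K_i}(M)$, we get $g\in\GG^i$, as claimed.

Now let $h\in\DD_0$. By (1), $h$ is isotopic to some $h_i\in\DD_{K_i}(M)$ for each $i$. By the claim, $h_i$ and $h_{i+1}$ are joined by a path in $\DD_{K_i}(M)$ for large $i$. The concatenation of these paths converges to $id_M$, so $h\in\DD_1$. Thus (a) holds.

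(4) \emph{Unions of solid tori.} Suppose the $K_i$ are solid tori and $M\not\cong\Sp^1\times\R^2$. By Lemma~\ref{solid} we may pass to a subsequence so that, for $i\geq2$, the fundamental group of $Q_i=K_{i+1}\setminus\Int K_i$ has trivial center. For $i\geq3$ let $\delta_i$ be a Dehn twist supported in a thin collar of $\partial K_i$ in $K_i$, in the direction of a nontrivial element $a_i\in\pi_1(\partial K_i)$. The translations of $\partial K_i$ extend to a torus action on $K_i$, so $\delta_i\in\DD_1$. Hence every infinite product $\delta=\prod_i\delta_i^{\,n_i}$ lies in $\DD_0\subset\HH(M)_0$.

Suppose $\delta\in\HH(M)_1$. An isotopy from $id_M$ to $\delta$ keeps $E=M\setminus\Int K_j$ inside $M\setminus K_1$ for some $j\geq2$. Take a base point in $Q_j$ outside the collars. On the subgroup $\pi_1(E)$ of $\pi_1(M\setminus K_1)$, the map $\delta_*$ is conjugation by the track $c$ of the base point. Since $\delta_*$ is the identity on $\pi_1(Q_j)$, the remark above gives $c=1$. If $n_i\neq0$ for some $i>j$, take the least such $i$. Then $\delta_*$ acts on $\pi_1(Q_i)$ as conjugation by $a_i^{\pm n_i}$. This is not the identity, since the center is trivial, and we have a contradiction.

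So $\delta\in\HH(M)_1$ only if $n_i=0$ for all large $i$. It follows that both $\DD_0$ and $\HH(M)_0$ have uncountably many path-components.
\end{proof}

\end{document}
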